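\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MM}{MM}

\begin{document}

\title{Shortest Even Cycles and Shortest Disjoint Paths\\ from All-Hops Walk Counts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph with $n$ vertices, $m$ edges and edge weights in $\{1,\ldots,M\}$. We study two problems: computing the length of a shortest cycle with an even number of edges when $G$ is directed, and computing the minimum total length of two disjoint paths between prescribed terminal pairs when $G$ is undirected. For unweighted graphs, the best previous bound we know of is $\tO(n^{3+\omega})$ for both problems. We solve the first problem in $\tO(Mmn)$ time. For unweighted graphs this matches, up to logarithmic factors, the classical bound for shortest cycles with no parity constraint, and it is optimal for sparse graphs under the $k$-Cycle hypothesis. For dense unweighted graphs we obtain $O(n^{2.66})$ time, and we decide whether an even cycle exists in $\tO(n^\omega)$ time. We solve the second problem in $\tO(M\min\{mn,n^\omega\})$ time. The algorithms are randomized. They reduce both problems to counting walks of every length, and they count these walks by an algebraic version of the sample-and-window method for all-hops shortest paths.
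\end{abstract}

\section{Introduction}

Finding a shortest cycle is one of the basic algorithmic problems on directed graphs. We are given a directed graph $G=(V,E,w)$ with $n$ vertices and $m$ edges, and we look for a simple cycle whose \emph{length}, the sum of its edge weights, is minimum. For unweighted graphs this takes $O(mn)$ time by breadth-first search, or $\tO(n^\omega)$ time by fast matrix multiplication \cite{IR78}, where $\omega<2.372$ is the matrix multiplication exponent. The same bounds hold if the cycle must have an odd number of edges, because a shortest odd closed walk is a simple cycle.

This argument fails for \emph{even} cycles, since a shortest even closed walk may consist of two odd cycles that touch. Even deciding whether a directed graph has an even cycle was open for decades. That problem is equivalent to P\'olya's permanent problem \cite{VY89}. It was solved by McCuaig \cite{McC04} and by Robertson, Seymour and Thomas \cite{RST99}, who gave an $O(n^3)$ time algorithm. The first polynomial time algorithm for the length of a \emph{shortest} even cycle is due to Bj\"orklund, Husfeldt and Kaski \cite{BHK22}. It is randomized and takes $\tO(n^{3+\omega})$ time on unweighted graphs.

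The \emph{shortest two disjoint paths} problem has a similar history. Here $G$ is undirected, $s_1,t_1,s_2,t_2$ are distinct vertices, and we want vertex-disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$ of minimum total length. Bj\"orklund and Husfeldt \cite{BH19} gave the first polynomial time algorithm, with a running time of about $n^{11}$. The methods of \cite{BHK22} reduce this to $\tO(n^{3+\omega})$.

Both algorithms compute permanents of polynomial matrices modulo $4$, and both are slower than ordinary shortest cycle algorithms by a factor of at least $n^3$. This raises the question of whether parity and disjointness constraints have to cost a polynomial factor at all.

\subsection{Our results}

All our algorithms are Monte Carlo and are correct with high probability.

\paragraph{Shortest even cycles.}
Our main result is that the classical $O(mn)$ bound extends to even cycles, up to logarithmic factors.

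\begin{restatable}{theorem}{Sparse}\label{thm:sparse}
Given a directed graph with edge weights in $\{1,\ldots,M\}$, one can compute the length of a shortest even cycle, or report that there is none, in $\tO(Mmn)$ time.
\end{restatable}

For sparse unweighted graphs the running time drops from about $n^{5.37}$ to $\tO(n^2)$. A standard reduction, recalled in Section~\ref{sec:lower}, shows that neither exponent in $mn$ can be lowered under the $k$-Cycle hypothesis.

\paragraph{Dense graphs.}
For dense graphs the bound of Theorem~\ref{thm:sparse} is cubic. We improve it by a polynomial factor.

\begin{restatable}{theorem}{Dense}\label{thm:dense}
Given an unweighted directed graph, one can compute the length of a shortest even cycle, or report that there is none, in $O(n^{2.66})$ time. If $\omega=2$, the running time is $n^{2.5+o(1)}$.
\end{restatable}

This is already faster than the (deterministic) algorithm of \cite{RST99} for the decision problem. For that problem we can do better still.

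\begin{restatable}{theorem}{Detect}\label{thm:detect}
One can decide whether a directed graph has an even cycle in $\tO(n^\omega)$ time.
\end{restatable}

\paragraph{Shortest two disjoint paths.}
We reduce this problem to four single-source computations, one for each terminal.

\begin{restatable}{theorem}{Paths}\label{thm:paths}
Given an undirected graph with edge weights in $\{1,\ldots,M\}$ and distinct vertices $s_1,t_1,s_2,t_2$, one can compute the minimum total length $\ell$ of vertex-disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$, or report that there are none, in $\tO(M\min\{mn,n^\omega\})$ time. If the paths exist, then $\ell$ can also be computed in $\tO(m\ell)$ time.
\end{restatable}

\paragraph{The all-hops method.}
Our starting point is the work of Vassilevska Williams, Xi, Xu and Zwick \cite{VXXZ24a} on all-hops shortest paths, in which distances are computed for every bound on the number of edges at once. Their key idea is that about $n/H$ sampled vertices, each with a window of $H$ consecutive hop counts, suffice to split long paths. They use one sample for each scale $H$, and a scale costs $H^2(n/H)^\omega\le n^\omega$. The same idea gives them an all-hops oracle with $\tO(mn)$ preprocessing time and $\tO(n)$ query time.

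We apply this idea in two steps. The first step turns our problems into all-hops problems. Let $\odd(X)$ be the part of $\det X$ contributed by odd permutations. We show that in characteristic $2$ the \emph{derivatives} of $\odd(X)/\det X$ have a closed form in terms of $X^{-1}$ (Lemma~\ref{lem:gradient}). No permanent then has to be computed. For even cycles it is enough to count the closed walks of every length through each vertex and each edge. For disjoint paths it is enough to count the walks of every length from the four terminals.

The second step computes these counts. Our formulas rely on exact cancellation, so we cannot use a vertex sample, which misses some walks. Instead we use $n/H$ virtual vertices, each attached to a block of $H$ real ones. Together with a window of $H$ hop counts they capture all walks (Lemma~\ref{lem:hitting}). The hierarchy of scales then gives an exact counting version of the all-hops oracle (Lemma~\ref{lem:scales}).

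\paragraph{Limitations.}
Like the main theorem of \cite{BHK22}, our theorems compute the optimal length. We can output an optimal cycle or pair of paths at the cost of an extra factor $O(n\log n)$, by the self-reduction in Section~\ref{sec:prelim}. For shortest even cycles in dense graphs we do not reach $\tO(n^\omega)$, and we leave that question open.

\subsection{Related results}

In undirected graphs, a shortest even cycle can be found in $O(n^2)$ time \cite{YZ97}. For directed graphs, the observation that $\odd(X)$ enumerates cycle covers containing an even cycle underlies \cite{VY89,BHK22}. Valiant \cite{Val79} showed how to compute permanents modulo powers of $2$, and the proof of Lemma~\ref{lem:gradient} uses his pairing of permutations for a matrix with two equal rows. Our proof of Theorem~\ref{thm:paths} adds up the three ways of splitting four terminals into sources and sinks, as in \cite{BH19}.

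The formula closest to ours is due to Akmal, Vassilevska Williams and Wein \cite{AVW24}. They cancel intersecting pairs of paths in characteristic $2$ by a sum over vertices and edges, in acyclic graphs and in undirected graphs where each path must itself be a shortest path. Our identities apply to arbitrary simple paths in graphs with cycles.

We also borrow several tools from computer algebra. The counting oracle of Section~\ref{sec:sparse} combines Wiedemann's method \cite{Wie86} with Storjohann's outer product formula for the adjugate \cite{Sto15}. Oracles of this kind, based on the Frobenius form, appear in \cite{SW19,KS23}, and Karczmarz and Sankowski \cite{KS23} also use a random diagonal to make the matrix generic. Our virtual vertices are block Krylov projections in the sense of \cite{EGG07}. Halving the dimension of a polynomial matrix while doubling its degree is used in \cite{JV05}. Stacking goes back to Keller-Gehrig \cite{Kel85}, and Lemma~\ref{lem:single} is a form of high-order lifting \cite{Sto03}.

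\section{Preliminaries}\label{sec:prelim}

We identify $V$ with $[n]=\{1,\ldots,n\}$. We may assume that there are no self-loops, parallel edges or isolated vertices, so $m=\Omega(n)$. Paths and cycles are simple, while walks need not be. Two opposite directed edges form an even cycle. We write $|P|$ for the number of edges of $P$ and $w(P)$ for its length.

The notation $\tO$ hides factors polylogarithmic in $Mn$. As is customary, we write $n^\omega$ for $n^{\omega+o(1)}$. We compute in a field $\FF$ of characteristic $2$ and size $\Theta((Mn)^c)$, for a large constant $c$, so a field operation takes $\tO(1)$ time. Signs can be ignored, and determinants equal permanents. By the Schwartz--Zippel lemma, a nonzero polynomial of degree $D$ vanishes at a uniformly random point with probability at most $D/|\FF|$.

For a Laurent series $F$, or a matrix of such series, $[z^k]F$ denotes the coefficient of $z^k$. The \emph{order} of $F$ is the least exponent with a nonzero coefficient. We use the derivation $\delta=z\frac{d}{dz}$. In characteristic $2$ it keeps the terms with odd exponents and deletes the others.

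Multiplication, division and modular inversion of polynomials of degree $D$ take $\tO(D)$ time. So does recovering, in lowest terms, a rational function with numerator degree less than $D$ and denominator degree at most $D$ from the first $2D$ terms of its series \cite{GG13}. Let $\MM(a,b,c)$ be the time to multiply an $a\times b$ matrix by a $b\times c$ matrix over $\FF$. If the entries are Laurent polynomials with exponents $O(D)$ in absolute value, the product takes $\tO(D\cdot\MM(a,b,c))$ time, by evaluation and interpolation.

We need the following case of Jacobi's identity for minors.

\begin{lemma}[Jacobi]\label{lem:jacobi}
Let $X$ be an invertible matrix in characteristic $2$, let $Y=X^{-1}$, and let $i\ne j$ and $k\ne l$. Deleting rows $i,j$ and columns $k,l$ from $X$ leaves a matrix of determinant $(Y_{ki}Y_{lj}+Y_{kj}Y_{li})\det X$. In particular, if $X$ is a nonsingular polynomial matrix, then $\det X$ divides every $2\times2$ minor of $\adj X=(\det X)Y$.
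\end{lemma}

\begin{definition}[all-hops walk counts]
Let $X=I+\sum_{r=1}^{D}A_rz^r$ with $A_r\in\FF^{n\times n}$. Regard each nonzero entry $(A_r)_{uv}$ as an edge from $u$ to $v$ of length $r$, labeled by that entry. Let $Y=X^{-1}=\sum_{i\ge0}(X+I)^i$ and $Y^{(k)}=[z^k]Y$. Then $Y^{(k)}_{uv}$ is the sum, over all walks of length $k$ from $u$ to $v$, of the product of the labels on the walk. We call the series $Y_{uv}$ the \emph{all-hops walk count} from $u$ to $v$.
\end{definition}

\begin{prop}[stacking]\label{prop:stack}
An $n\times n$ polynomial matrix of degree $O(D)$ can be multiplied by a polynomial vector of degree $O(Dn)$ in $\tO(Dn^\omega)$ time.
\end{prop}

\begin{proof}
Write the vector as $\sum_i z^{iD}y_i$, with $O(n)$ vectors $y_i$ of degree less than $D$. Multiply by the matrix whose columns are the $y_i$, and add up the shifted columns of the result.
\end{proof}

The next lemma computes one column of walk counts. Its proof uses windows around geometrically growing lengths, like the single-pair algorithm of \cite{VXXZ24a}.

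\begin{lemma}\label{lem:single}
Suppose that $A_1,\ldots,A_D$ have $\mu$ nonzero entries in total, and let $y\in\FF^n$. Then $Yy\bmod z^L$ can be computed in $\tO((\mu+n)L)$ time. If $L=O(Dn)$, it can also be computed in $\tO(Dn^\omega)$ time.
\end{lemma}

\begin{proof}
The first bound follows from the recurrence $Y^{(k)}y=\sum_rA_rY^{(k-r)}y$ for $k\ge1$.

For the second bound, define for $a\ge1$
\[
R_a=\sum_{i,r:\ i<a\le i+r}Y^{(i)}A_r\,z^{i+r-a}.
\]
This matrix has degree less than $D$, and it is obtained from $Y^{(a-D)},\ldots,Y^{(a-1)}$ by one polynomial matrix product. Splitting a walk at the edge where its length first reaches $a$ gives
\begin{equation}\label{eq:split}
Y^{(a+t)}=[z^t](R_aY)\qquad\text{for all }t\ge0.
\end{equation}

For $a=2D,4D,8D,\ldots$ we compute the window $\langle Y^{(k)}\rangle_{a-2D\le k<a+2D}$ and the vector $Yy\bmod z^a$. For $a=2D$ we invert $X$ modulo $z^{4D}$ by Newton iteration. The window at $a$ determines $R_a$ and $R_{a-D}$. By \eqref{eq:split},
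\[
Y^{(2a+t)}=
\begin{cases}
[z^{a+t}](R_aY)&\text{for }0\le t<2D,\\
[z^{a+D+t}](R_{a-D}Y)&\text{for }-2D\le t<0.
\end{cases}
\]
Both expressions use only coefficients of $Y$ in the window at $a$. So the window at $2a$ costs $O(1)$ products of $n\times n$ matrices of degree $O(D)$. Again by \eqref{eq:split}, the next $a$ coefficients of $Yy$ are the first $a$ coefficients of $R_a(Yy\bmod z^a)$, which Proposition~\ref{prop:stack} provides. There are $O(\log n)$ rounds, each taking $\tO(Dn^\omega)$ time.
\end{proof}

Finally, we recall how to obtain an optimal solution from the optimal length. Keep a set of chosen edges, initially empty, and a list of candidate edges. By binary search, find the shortest prefix of the list that, together with the chosen edges, still contains an optimal solution. If the prefix is empty, stop. Otherwise, move its last edge to the chosen set and discard all later candidates. Every chosen edge lies in all remaining optimal solutions. So after at most $n$ rounds the chosen edges form an optimal solution.

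\section{The Odd Part of the Determinant}\label{sec:odd}

This section proves the identity behind all of our algorithms and deduces Theorem~\ref{thm:detect}. Let $X=(x_{uv})$ be an $n\times n$ matrix of independent variables in characteristic $2$, and define
\[
\odd(X)=\sum_{\sigma\text{ odd}}\ \prod_{u}x_{u,\sigma(u)},\qquad
\rho=\frac{\odd(X)}{\det X}.
\]
Define matrices $Y$, $N$ and $Z$ by
\[
Y=X^{-1},\qquad N_{uv}=x_{uv}^2\,Y_{vu},\qquad Z=Y+YNY.
\]
All these quantities are polynomials in the $x_{uv}$ and $1/\det X$. Identities between them therefore remain valid when we substitute any invertible matrix over a commutative ring of characteristic $2$.

\begin{lemma}\label{lem:gradient}
For all $u,v$ we have $\partial\rho/\partial x_{uv}=Z_{vu}$.
\end{lemma}

\begin{proof}
Let $Z'_{vu}=\partial\rho/\partial x_{uv}$. It suffices to show that $XZ'=I+NY$. Consider the derivation $\mathcal D_{ij}=\sum_kx_{jk}\,\partial/\partial x_{ik}$. Since $(XZ')_{ji}=\mathcal D_{ij}\rho$, we have to prove
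\begin{equation}\label{eq:goal}
\mathcal D_{ij}\rho=I_{ji}+\sum_kx_{jk}^2Y_{kj}Y_{ki}.
\end{equation}
Both $\odd(X)$ and $\det X$ are linear in row $i$, so $\mathcal D_{ij}$ acts on them by replacing row $i$ with row $j$.

If $i=j$, then $\mathcal D_{ii}$ fixes both $\odd(X)$ and $\det X$, so $\mathcal D_{ii}\rho=0$. The right side of \eqref{eq:goal} is $1+(\sum_kx_{ik}Y_{ki})^2=1+1=0$.

Now let $i\ne j$. Then $\mathcal D_{ij}\det X=0$, and so $\mathcal D_{ij}\rho=\odd(X')/\det X$, where $X'$ is $X$ with row $i$ replaced by row $j$. Pair each permutation $\sigma$ with the one obtained by exchanging $\sigma(i)$ and $\sigma(j)$. The two have the same product in $X'$, and exactly one of them is odd. A pair is specified by the set $\{k,l\}=\{\sigma(i),\sigma(j)\}$ and a bijection between the remaining rows and columns. Summing over the bijections and applying Lemma~\ref{lem:jacobi}, we get
\begin{align*}
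\mathcal D_{ij}\rho
&=\sum_{k<l}x_{jk}x_{jl}\,(Y_{ki}Y_{lj}+Y_{kj}Y_{li})
=\sum_{k\ne l}(x_{jk}Y_{ki})(x_{jl}Y_{lj})\\
&=(XY)_{ji}(XY)_{jj}+\sum_kx_{jk}^2Y_{ki}Y_{kj}.
\end{align*}
As $(XY)_{ji}=0$, this is \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:delta}
If $X$ is a polynomial matrix in $z$ with $X(0)=I$, then
\begin{equation}\label{eq:delta}
\delta\rho=\sum_{u,v}\Bigl(Y_{vu}\,\delta X_{uv}+X_{uv}^2\,Y_{vu}\,\delta Y_{vu}\Bigr).
\end{equation}
\end{cor}

\begin{proof}
By Lemma~\ref{lem:gradient} and the chain rule, $\delta\rho=\tr(Z\,\delta X)=\tr(Y\,\delta X)+\tr(NY(\delta X)Y)$. Differentiating $XY=I$ shows that $Y(\delta X)Y=\delta Y$.
\end{proof}

A permutation is odd exactly when it has an odd number of even cycles. Hence, if $X$ is supported on the diagonal and the edges of $G$, and $G$ has no even cycle, then $\odd(X)=0$. This leads to our first algorithm.

\Detect*

\begin{proof}
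Put independent variables on the diagonal of $X$ and at the edges of $G$, and zeros elsewhere. If $G$ has no even cycle, then $\rho$ is identically zero in these variables, so $Z_{vv}=\partial\rho/\partial x_{vv}=0$ for all $v$.

Suppose that $C$ is an even cycle, and let $x(C)$ be the product of its edge variables. Setting all other edge variables to zero gives
\[
\rho=\frac{x(C)}{x(C)+\prod_{u\in C}x_{uu}}.
\]
For $v\in C$, the derivative of this function with respect to $x_{vv}$ is nonzero. So $(\det X)^3Z_{vv}$ is a nonzero polynomial of degree at most $3n$.

The algorithm substitutes random elements of $\FF$, which makes $X$ invertible with high probability. It computes $Z$ by one inversion and two matrix products, and reports an even cycle if the diagonal of $Z$ is nonzero.
\end{proof}

\section{Shortest Even Cycles in Sparse Graphs}\label{sec:sparse}

We now turn to our main theorem, restated here.

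\Sparse*

Choose random labels $\alpha_e\in\FF$ for $e\in E$ and $\beta_v\in\FF$ for $v\in V$. Let $D=2M+1$ and set
\[
X_{uv}=\alpha_{uv}z^{2w(u,v)}\quad\text{for }(u,v)\in E,\qquad X_{vv}=1+\beta_vz+z^D,
\]
with all other entries zero. The terms $\beta_vz$ make a shortest even cycle visible to $\delta$. The terms $z^D$ ensure that $\Delta=\det X$ is monic of degree $nD$, while the entries of $\adj X$ have degree at most $(n-1)D$.

\begin{claim}\label{cl:order}
If $G$ has no even cycle, then $\delta\rho=0$. If a shortest even cycle has length $\ell$, then with high probability $\delta\rho$ has order $2\ell+1$.
\end{claim}

\begin{proof}
The first statement holds because $\odd(X)=0$. For a cycle $C$ of $G$, let $\alpha(C)$ be the product of its edge labels, and let
\[
f(C)=\frac{\alpha(C)\,z^{2w(C)}}{\prod_{v\in C}X_{vv}}.
\]
This series is divisible by $z^4$. Divide the numerator and the denominator of $\rho$ by $\prod_vX_{vv}$. The denominator becomes the sum of $\prod_{C\in\mathcal C}f(C)$ over all families $\mathcal C$ of vertex-disjoint cycles, which is $1$ modulo $z^4$. The numerator becomes the same sum over the families with an odd number of even cycles. Modulo $z^{2\ell+2}$, such a family contributes only if it consists of a single even cycle of length $\ell$. Thus
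\[
\rho\equiv z^{2\ell}\sum_{\substack{C\text{ even}\\ w(C)=\ell}}\alpha(C)\Bigl(1+z\sum_{v\in C}\beta_v\Bigr)\pmod{z^{2\ell+2}}.
\]
So $\delta\rho$ is divisible by $z^{2\ell+1}$, and its coefficient there is $\sum_C\sum_{v\in C}\alpha(C)\beta_v$. The monomials in this sum are distinct. It is therefore a nonzero polynomial of degree at most $n+1$ in the labels.
\end{proof}

Only the $m+n$ pairs $(u,v)$ that are edges or diagonal positions contribute to \eqref{eq:delta}. We obtain their walk counts from the following oracle. It uses a single virtual vertex attached to all of $V$, represented by the all-ones vector $\one$.

\begin{lemma}\label{lem:oracle}
With high probability, after $\tO(Mmn)$ preprocessing time one can compute $Y_{vu}\bmod z^{2nD}$ for any given $u,v\in V$ in $\tO(Mn)$ time.
\end{lemma}

\begin{proof}
Write $B=\adj X$, and let $p=B\one$, $q=B^{\mathsf T}\one$ and $s=\one^{\mathsf T}B\one$.

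We first show that $s$ and $\Delta$ are coprime with high probability. Consider their resultant, taken with formal degrees $(n-1)D$ and $nD$. It is a polynomial of degree at most $2n^2D$ in the labels. Since $\Delta$ is monic, it vanishes exactly when $s$ and $\Delta$ have a common factor. To see that it is not the zero polynomial, set all $\alpha_e$ to zero and take distinct values $\beta_v$. The polynomials $X_{vv}$ are then pairwise coprime, because two of them differ by a nonzero scalar multiple of $z$, and $X_{vv}(0)=1$. An irreducible factor of $\Delta=\prod_vX_{vv}$ therefore divides all but one of the terms of $s=\sum_v\prod_{u\ne v}X_{uu}$, and so it does not divide $s$.

To preprocess, compute $Y\one$ and $Y^{\mathsf T}\one$ modulo $z^{2nD}$ by the first bound of Lemma~\ref{lem:single}. This takes $\tO(Mmn)$ time. The fraction $s/\Delta=\one^{\mathsf T}Y\one$ is in lowest terms, so we can recover $s$ and $\Delta$ from its first $2nD$ terms. Then compute $p=\Delta Y\one$, $q=\Delta Y^{\mathsf T}\one$ and $s^{-1}\bmod\Delta$, in $\tO(Mn^2)$ time.

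To answer a query, observe that by Lemma~\ref{lem:jacobi}
\[
sB_{vu}+p_vq_u=\sum_{i,j}\bigl(B_{vu}B_{ij}+B_{vj}B_{iu}\bigr)\equiv0\pmod\Delta.
\]
Since $\deg B_{vu}<\deg\Delta$, we have $B_{vu}=p_vq_us^{-1}\bmod\Delta$. Finally, $Y_{vu}=B_{vu}/\Delta$. These are $O(1)$ operations on polynomials of degree $O(Mn)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Query the oracle for $Y_{vu}$ for every edge $(u,v)$, and for $Y_{vv}$ for every vertex $v$. Evaluate \eqref{eq:delta} modulo $z^{2nD}$. The total time is $\tO(Mmn)$. Every cycle has length at most $Mn$, and $2Mn+1<2nD$, so Claim~\ref{cl:order} gives the answer.
\end{proof}

\section{Shortest Even Cycles in Dense Graphs}\label{sec:dense}

In a dense graph, the walk counts in \eqref{eq:delta} have $\Theta(n^3)$ coefficients in total. To prove the next theorem we must avoid writing them down.

\Dense*

Add isolated vertices so that $n=2^J$. Let $A$ have random entries $A_{uv}=\alpha_{uv}$ for $(u,v)\in E$ and $A_{vv}=\beta_v$ for $v\in V$, and zeros elsewhere. In this section $X=I+zA$, so $Y=\sum_{i\ge0}A^iz^i$. The diagonal lets a single coefficient of $\rho$ test for cycles with \emph{at most} $h$ edges.

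\begin{claim}\label{cl:monotone}
With high probability, for every $h\le n+1$ we have $[z^h]\rho\ne0$ if and only if $G$ has an even cycle with at most $h$ edges.
\end{claim}

\begin{proof}
If there is no such cycle, then $z^{h+1}$ divides $\odd(X)$. Otherwise, let $C$ be such a cycle and let $v\in C$. Set all labels to zero except $\beta_v$ and those on the edges of $C$. Then $\rho=f/(1+f)$, where $f=\alpha(C)z^{|C|}/(1+\beta_vz)$. Hence $[z^h]\rho$ contains the monomial $\alpha(C)\beta_v^{h-|C|}$ with coefficient $1$. So $[z^h]\rho$ is a nonzero polynomial of degree $h$ in the labels. A union bound over $h$ finishes the proof.
\end{proof}

We binary search over the odd values $3\le h\le n+1$. For these values $[z^h]\rho=[z^h]\delta\rho$. Since $X_{uv}^2=I_{uv}+z^2A_{uv}^2$, Corollary~\ref{cor:delta} gives
\begin{equation}\label{eq:coefficient}
[z^h]\rho=\tr(A^h)+[z^h]\sum_vY_{vv}\,\delta Y_{vv}+[z^{h-2}]\sum_{u,v}A_{vu}^2\,Y_{uv}\,\delta Y_{uv}.
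\end{equation}
The trace takes $\tO(n^\omega)$ time by repeated squaring. For the other two terms, fix $W\in\FF^{n\times n}$ and $0\le L\le n+1$, and define the bilinear form
\[
\langle F,F'\rangle=[z^L]\sum_{u,v}W_{uv}\,F_{uv}\,\delta F'_{uv}.
\]
Both terms have the form $\langle Y,Y\rangle$, so it remains to compute this quantity.

\paragraph{Samples and windows.}
For $0\le j\le J$, partition $V$ into blocks of $2^j$ consecutive vertices. Let $S_j$ be the $n\times(n/2^j)$ matrix whose columns are the indicator vectors of the blocks, so $S_0=I$. The columns of $S_j$ are the virtual vertices of scale $2^j$, and $A^iS_j$ counts the $i$-hop walks that end in each block. The next lemma takes the place of the hitting set lemma.

\begin{lemma}\label{lem:hitting}
With high probability, for every $j$ the $n\times n$ matrix $K_j=[\,S_j\ \ AS_j\ \cdots\ A^{2^j-1}S_j\,]$ is invertible.
\end{lemma}

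\begin{proof}
If all $\alpha_e$ are zero, then after permuting columns $K_j$ is block diagonal, and each block is a Vandermonde matrix in the $\beta_v$. So $\det K_j$ is a nonzero polynomial of degree at most $n^2$ in the labels.
\end{proof}

We assume from now on that this event holds. Let $H=2^j$. Every matrix $B$ with $n$ rows can then be written as
\begin{equation}\label{eq:expand}
B=\sum_{0\le i<H}A^iS_jB_i,
\end{equation}
where $B_0,\ldots,B_{H-1}$ are the blocks of rows of $K_j^{-1}B$. For $a=O(n)$, the matrices $A^{a+i}S_j$ with $0\le i<4H$ can be computed in $\tO(n^\omega)$ total time. Indeed, they have $4n$ columns together, and multiplying the first $2^r$ of them, placed side by side, by $A^{2^r}$ gives the next $2^r$. In particular, $K_j$ and $K_j^{-1}$ take $\tO(n^\omega)$ time.

\begin{lemma}\label{lem:window}
For $H=2^j\le n$ and $0\le a=O(n)$, the matrices $A^a,\ldots,A^{a+H-1}$ can be computed in $\tO(H\cdot\MM(n,n/H,n))$ time.
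\end{lemma}

\begin{proof}
Apply \eqref{eq:expand} to $B=I$. For $0\le t<H$ we get
\[
A^{a+t}=[z^t]\Bigl(\sum_{0\le i<2H}A^{a+i}S_jz^i\Bigr)\Bigl(\sum_{0\le i<H}B_iz^{-i}\Bigr).
\]
This is one product with inner dimension $n/H$ and exponents $O(H)$. The time to prepare the factors is absorbed, because $\MM(n,n,n)=O(H\cdot\MM(n,n/H,n))$.
\end{proof}

\paragraph{One term for each scale.}
The oracle of \cite{VXXZ24a} expresses all-hops distances as a minimum, over scales $H$ and about $n/H$ sampled vertices, of min-plus convolutions of sequences of length $O(H)$. The following lemma is the corresponding statement for walk counts. Negative exponents are what allow it to be exact.

\begin{lemma}\label{lem:scales}
In $\tO(n^\omega)$ time one can compute Laurent polynomial matrices $P_j$ of size $n\times(n/2^j)$ and $Q_j$ of size $(n/2^j)\times n$, for $0\le j\le J$, such that:
\begin{enumerate}
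\item all exponents in $P_j$ and $Q_j$ have absolute value less than $2^{j+2}$;
\item for $j<J$, all exponents in $P_jQ_j$ lie strictly between $-2^{j+2}$ and $0$;
\item the matrix $\widehat Y=\sum_{j=0}^JP_jQ_j$ agrees with $Y$ at every exponent up to $2n$, including the negative ones.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j<J$ and $H=2^j$. By \eqref{eq:expand} at scale $2H$, write $S_j=\sum_{0\le i<2H}A^iS_{j+1}B_i$, and put $C_j=\sum_{0\le i<2H}B_iz^{-i}$. For every $t\ge0$,
\[
[z^t](YS_{j+1}C_j)=\sum_{0\le i<2H}A^{t+i}S_{j+1}B_i=A^tS_j.
\]
Let $P_j$ consist of the terms of $YS_{j+1}C_j$ with negative exponents. We have shown that
\[
YS_j=P_j+YS_{j+1}C_j.
\]
Define $Q_0=I$ and $Q_{j+1}=C_jQ_j$. Then $YS_jQ_j=P_jQ_j+YS_{j+1}Q_{j+1}$. Starting from $Y=YS_0Q_0$, we obtain
\[
Y=\sum_{j<J}P_jQ_j+YS_JQ_J.
\]

For $j<J$ the exponents of $P_j$ lie in $(-2^{j+1},0)$. By induction, the exponents of $Q_j$ lie in $(-2^{j+1},0]$ for all $j\le J$. Set $P_J=YS_J\bmod z^{4n}$. Since the exponents of $Q_J$ exceed $-2n$, this truncation changes only exponents above $2n$. The three properties follow.

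For $j<J$, the matrix $P_j$ depends only on $C_j$ and $YS_{j+1}\bmod z^{2H}$. So each of $P_j$ and $Q_{j+1}$ is obtained from a product with exponents $O(H)$, in which one dimension is $n$ and the other two are at most $n/H$. Cutting the long dimension into $H$ parts, we can compute such a product in
\[
\tO\bigl(H\cdot H\cdot(n/H)^\omega\bigr)\le\tO(n^\omega)
\]
time. There are $O(\log n)$ scales.
\end{proof}

We handle the small scales by explicit windows, and the large scales by enumerating pairs of virtual vertices.

\begin{lemma}\label{lem:form}
For any power of two $k\le n/2$, the value $\langle Y,Y\rangle$ can be computed in time
\[
\tO\bigl(k\cdot\MM(n,n/k,n)+\MM(n,n^2/k,n)\bigr).
\]
\end{lemma}

\begin{proof}
Let $U=\sum_{2^j<k}P_jQ_j$ and $T=\sum_{2^j\ge k}P_jQ_j$, so that $T=\widehat Y+U$. By Lemma~\ref{lem:scales}, we have $\langle Y,Y\rangle=\langle\widehat Y,\widehat Y\rangle$, and the exponents of $U$ lie in $(-2k,0)$. In particular $\langle U,U\rangle=0$. Expanding $\langle T,T\rangle$ gives
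\[
\langle Y,Y\rangle=\langle T,T\rangle+\langle U,\widehat Y\rangle+\langle\widehat Y,U\rangle.
\]

\emph{Small scales.} We compute $U$ explicitly. For $2^j<k$, the product $P_jQ_j$ takes $\tO(2^j\MM(n,n/2^j,n))$ time. This is $\tO(k\cdot\MM(n,n/k,n))$, as we see by cutting the inner dimension into $k/2^j$ parts.

The two mixed terms involve only the coefficients of $\widehat Y$ with exponents $L+1,\ldots,L+2k-1$. These exponents are at most $2n$, so the coefficients are the corresponding powers of $A$. Two applications of Lemma~\ref{lem:window} with $H=k$ provide them. The mixed terms then take $\tO(kn^2)$ further time.

\emph{Large scales.} The value $\langle T,T\rangle$ is the sum of $O(\log^2n)$ terms $\langle P_iQ_i,P_jQ_j\rangle$ with $2^i,2^j\ge k$. Fix one of them. By the product rule, $\delta(P_jQ_j)=P'Q'$, where
\[
P'=\begin{pmatrix}\delta P_j&P_j\end{pmatrix},\qquad Q'=\begin{pmatrix}Q_j\\ \delta Q_j\end{pmatrix}.
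\]
For all $u,v\in V$,
\[
[z^L]\Bigl((P_iQ_i)_{uv}\,(P'Q')_{uv}\Bigr)
=\sum_{x,y,t}\ [z^t]\bigl((P_i)_{ux}P'_{uy}\bigr)\cdot[z^{L-t}]\bigl((Q_i)_{xv}Q'_{yv}\bigr).
\]
The right side is the $(u,v)$ entry of a product of two matrices over $\FF$ with inner index $(x,y,t)$. The number of relevant triples is
\[
\frac n{2^i}\cdot\frac{2n}{2^j}\cdot O\bigl(\max\{2^i,2^j\}\bigr)=O(n^2/k).
\]
By fast polynomial multiplication, the two matrices can be built in time nearly linear in their size. We multiply them in $\tO(\MM(n,n^2/k,n))$ time and add up the entries of the product with weights $W_{uv}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
By Claim~\ref{cl:monotone} and \eqref{eq:coefficient}, it suffices to apply Lemma~\ref{lem:form} $O(\log n)$ times. Let $\omega(1,\kappa,1)$ be the exponent of $\MM(n,n^\kappa,n)$. It is a nondecreasing convex function of $\kappa$ \cite{LR83}, and by \cite{VXXZ24b},
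\[
\omega(1,0.35,1)\le2.002,\qquad\omega(1,1.2,1)\le2.536,\qquad\omega(1,1.5,1)\le2.795.
\]
Take $k=\Theta(n^{0.657})$. The first term of Lemma~\ref{lem:form} has exponent at most $0.657+2.002=2.659$. The second has exponent
\[
\omega(1,1.343,1)\le2.536+\frac{0.143}{0.3}\cdot0.259<2.66.
\]
If $\omega=2$, take $k=\Theta(\sqrt n)$, and both exponents are $2.5$.
\end{proof}

\section{Shortest Two Disjoint Paths}\label{sec:paths}

This section is devoted to the following theorem.

\Paths*

We return to the notation of Section~\ref{sec:odd}. For a path $P$ in the complete directed graph on $V$, let $x(P)$ be the product of the entries of $X$ along $P$. For distinct vertices $a,b,c,d$, define
\[
\Pi_{ab|cd}=\frac1{\det X}\sum_{P,Q}x(P)\,x(Q)\,\det X[V\setminus(P\cup Q)],
\qquad
\Gamma_{ab,cd}=\sum_{u,v}x_{uv}^2\,Y_{au}Y_{bu}Y_{vc}Y_{vd}.
\]
The first sum is over vertex-disjoint paths $P$ from $a$ to $b$ and $Q$ from $c$ to $d$, and $X[S]$ denotes a principal submatrix. The second sum is over all ordered pairs, including those with $u=v$.

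\begin{lemma}\label{lem:paths}
If $X$ is a symmetric invertible matrix in characteristic $2$, then
\[
\Pi_{ab|cd}=Y_{ab}Y_{cd}+\Gamma_{ab,cd}+\Gamma_{ac,db}+\Gamma_{ad,bc}.
\]
\end{lemma}

\begin{proof}
We first let the entries of $X$ be independent variables, and impose symmetry at the end. Let $\partial_1=\partial/\partial x_{ca}$ and $\partial_2=\partial/\partial x_{db}$. We compute $\partial_1\partial_2\det X$ and $\partial_1\partial_2\odd(X)$ in two ways.

A permutation $\sigma$ with $\sigma(c)=a$ and $\sigma(d)=b$ consists of these two arcs, disjoint paths $P,Q$ from $\{a,b\}$ to $\{c,d\}$, and a permutation $\tau$ of the other vertices. Call the triple $(P,Q,\tau)$ \emph{negative} if $(-1)^{|P|+|Q|}\operatorname{sgn}\tau=-1$. Expand the determinants $\det X[V\setminus(P\cup Q)]$ in the definition of $\Pi$ as sums over $\tau$, and let $\Theta$, with the same subscripts, be the part that comes from negative triples.

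If the paths lead from $a$ to $c$ and from $b$ to $d$, they close into two cycles of $\sigma$, and $\sigma$ is odd exactly when the triple is negative. Otherwise they close into one cycle, and $\sigma$ is odd exactly when the triple is not negative. Therefore
\begin{align}
\frac{\partial_1\partial_2\det X}{\det X}&=\Pi_{ac|bd}+\Pi_{ad|bc},\label{eq:det-comb}\\
\frac{\partial_1\partial_2\odd(X)}{\det X}&=\Theta_{ac|bd}+\Theta_{ad|bc}+\Pi_{ad|bc}.\label{eq:odd-comb}
\end{align}

On the other hand, $\partial_1\det X=Y_{ac}\det X$, $\partial_2\det X=Y_{bd}\det X$ and $\partial_2Y_{uv}=Y_{ud}Y_{bv}$. So the left side of \eqref{eq:det-comb} equals $Y_{ac}Y_{bd}+Y_{ad}Y_{bc}$, and
\begin{equation}\label{eq:common}
\Pi_{ac|bd}+Y_{ac}Y_{bd}=\Pi_{ad|bc}+Y_{ad}Y_{bc}.
\end{equation}

By Lemma~\ref{lem:gradient}, $\partial_1\rho=Z_{ac}$ and $\partial_2\rho=Z_{bd}$. Squares have derivative zero, so $\partial_2N_{uv}=x_{uv}^2Y_{vd}Y_{bu}$. Differentiating $Z=Y+YNY$ gives
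\begin{align*}
\partial_2Z_{ac}&=Y_{ad}Y_{bc}+Y_{ad}(YNY)_{bc}+(YNY)_{ad}Y_{bc}+\Gamma_{ab,cd}\\
&=Y_{ad}Y_{bc}+Y_{ad}Z_{bc}+Z_{ad}Y_{bc}+\Gamma_{ab,cd}.
\end{align*}
Since $\odd(X)=\rho\det X$, the left side of \eqref{eq:odd-comb} equals
\[
\partial_2Z_{ac}+Z_{ac}Y_{bd}+Y_{ac}Z_{bd}+\rho\,(Y_{ac}Y_{bd}+Y_{ad}Y_{bc}).
\]
Define $\Lambda_{ac|bd}=\Theta_{ac|bd}+Z_{ac}Y_{bd}+Y_{ac}Z_{bd}+\rho\,Y_{ac}Y_{bd}$, and likewise for other subscripts. Then \eqref{eq:odd-comb} becomes
\begin{equation}\label{eq:one-split}
\Pi_{ad|bc}+Y_{ad}Y_{bc}=\Gamma_{ab,cd}+\Lambda_{ac|bd}+\Lambda_{ad|bc}.
\end{equation}

Now let $X$ be symmetric. Then $Y$, $N$ and $Z$ are symmetric, and reversing a path changes neither $x(P)$ nor $|P|$. So $\Pi$ and $\Lambda$ depend only on the partition of the four vertices into two pairs. Add up \eqref{eq:one-split} for the three cyclic shifts of $(b,c,d)$. Each of the three values of $\Lambda$ appears twice and cancels. By \eqref{eq:common} and its shifts, each of the three left sides equals $\Pi_{ab|cd}+Y_{ab}Y_{cd}$. In characteristic $2$ their sum has this value too, which proves the lemma.
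\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Choose a random label $\alpha_e\in\FF$ for each edge $e=\{u,v\}$. Set $X_{uv}=X_{vu}=\alpha_ez^{w(e)}$, put ones on the diagonal, and put zeros elsewhere. Every principal minor of $X$ has constant term $1$.

If the required paths do not exist, then $\Pi=\Pi_{s_1t_1|s_2t_2}$ is zero. Otherwise, $\Pi$ is divisible by $z^\ell$, and $[z^\ell]\Pi$ is the sum of $\alpha(P)\alpha(Q)$ over the optimal pairs $(P,Q)$. A pair is determined by its edge set, so this is a nonzero polynomial of degree at most $n$ in the labels. Thus $\Pi$ has order $\ell$ with high probability. As $\ell<Mn$, it suffices to compute $\Pi\bmod z^L$ for $L=Mn$.

Since $Y$ is symmetric, the formula of Lemma~\ref{lem:paths} involves only the four columns of $Y$ indexed by the terminals. Lemma~\ref{lem:single} gives these columns modulo $z^L$ in $\tO(mL)$ time, or alternatively in $\tO(Mn^\omega)$ time.

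To compute $\Gamma_{ab,cd}\bmod z^L$, form the vectors $p=(Y_{au}Y_{bu})_{u\in V}$ and $q=(Y_{vc}Y_{vd})_{v\in V}$ in $\tO(nL)$ time. Next, multiply $q$ by the matrix $(X_{uv}^2)_{u,v}$, which has degree at most $2M$ and $O(m)$ nonzero entries, each a monomial. This takes $\tO(mL)$ time directly, or $\tO(Mn^\omega)$ time by Proposition~\ref{prop:stack}. Finally, take the inner product with $p$ in $\tO(nL)$ time.

The total time is $\tO(M\min\{mn,n^\omega\})$. For the bound $\tO(m\ell)$, try $L=2,4,8,\ldots$ and stop as soon as $\Pi\bmod z^L$ is nonzero or $L\ge Mn$.
\end{proof}

\section{Conditional Lower Bounds}\label{sec:lower}

For completeness, we record the standard reduction showing that Theorem~\ref{thm:sparse} is tight. The \emph{$k$-Cycle hypothesis} \cite{AHR19} states that for every $\varepsilon>0$ there is a constant $k$ such that no randomized algorithm detects a cycle with $k$ edges in an $m$-edge directed graph in $O(m^{2-\varepsilon})$ time.

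\begin{prop}
Let $\varepsilon>0$. Under the $k$-Cycle hypothesis, the length of a shortest even cycle in an unweighted directed graph cannot be computed in $O(mn^{1-\varepsilon})$ time or in $O(m^{1-\varepsilon}n)$ time. If triangle detection requires $n^{\omega-o(1)}$ time, then so does this problem.
\end{prop}

\begin{proof}
Give each vertex of the input graph a random color in $\mathbb Z_k$, and keep only the edges that go from some color $i$ to color $i+1$. All remaining cycles have at least $k$ edges, and a fixed $k$-cycle survives with probability at least $k^{-k}$. Replace each vertex $v$ by an edge from $v_{\rm in}$ to $v_{\rm out}$, where $v_{\rm in}$ takes the incoming edges of $v$ and $v_{\rm out}$ takes the outgoing ones. This doubles the length of every cycle. So the shortest even cycle has length $2k$ exactly when some $k$-cycle survived.

For constant $k$, we can therefore detect a $k$-cycle by $O(\log n)$ shortest even cycle computations on graphs with $O(n)$ vertices and $O(m)$ edges. Since $n=O(m)$, either of the two running times would give an $\tO(m^{2-\varepsilon})$ time algorithm for every $k$. Taking $k=3$ gives the second statement.
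\end{proof}

\end{document}
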